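\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wt}{\widetilde}

\title{On the zeros of isomonodromic tau-functions in arbitrary rank and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the zeros of an isomonodromic tau-function are distributed when its data are large. The result applies to connections with simple poles of any rank, on curves of any genus, with no assumption on the spectral curve. For data of size $N$, the zero divisor is given by the Hopf differential of the harmonic metric of non-abelian Hodge theory, a term of order $N^2$, up to an error $O(N^{3/2}\sqrt{\log N})$. On a closed surface the main term is the Levi form of the energy. For iterated Schlesinger transformations with symmetric weights and flags in general position, we evaluate the limit in terms of periods of Strebel differentials. As an application, we find the limiting zero distribution of the Hankel determinants of the elliptic orthogonal polynomials of Desiraju, Lasic Latimer and Roffelsen.
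\end{abstract}

\tableofcontents

\section{Introduction}

Moment determinants of orthogonal polynomials are among the most explicit isomonodromic tau-functions. At their zeros the polynomials cease to exist, and the associated solutions of the Schlesinger equations have poles. As the degree grows, these zeros are seen to fill two-dimensional regions in regular patterns.

One such pattern was found by Desiraju, Lasic Latimer and Roffelsen \cite{DLR} in their study of elliptic orthogonal polynomials (EOPs). For the constant weight on $\gamma=[\frac\tau2,\frac\tau2+1]$, their moment determinants factor into the Hankel determinants
\begin{equation}\label{eq:hankel}
\Delta_n^{\rm ev}(\tau)=\det\Big(\int_\gamma\wp^{i+j}dz\Big)_{i,j=0}^{n-1},\qquad
\Delta_n^{\rm odd}(\tau)=\det\Big(\int_\gamma(\wp')^2\wp^{i+j}dz\Big)_{i,j=0}^{n-1}.
\end{equation}
They identify the first with a Painlev\'e VI tau-function and plot the zeros of both. Large degree asymptotics and curves of higher genus are among the directions they leave open.

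The question behind these plots is a general one: where does a tau-function with large data vanish? The published answers known to us concern particular $2\times2$ families, mostly rational solutions of Painlev\'e equations \cite{BB,BM,MR,BaB}. For Painlev\'e VI, see \cite{Bre} and the survey \cite{Guz}. For Schlesinger systems of general rank, Takasaki \cite{Tak} gave a heuristic Whitham description in the regime where the spectral curve is smooth. In this paper we answer the question for connections with simple poles, in every rank and genus.

The setting is as follows. Let $X$ be a compact Riemann surface of genus $g$ with a set $P$ of $k$ marked points, where $2g-2+k>0$. Let $E$ be a holomorphic bundle of rank $r$ and degree zero, with a connection $\nabla$, locally $d-A(z)dz$, having at most simple poles on $P$. We call $(E,\nabla)$ \emph{stable} if every non-zero proper invariant subbundle has negative degree. This holds, for instance, when the monodromy is irreducible.

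Deform the complex structure to $dz+\mu_t\,d\bar z$, where $\mu_t$ is smooth, depends holomorphically on $t$ and vanishes near $P$. Keeping the flat bundle and its extension over $P$ fixed gives the isomonodromic family $E_t$ over the Teichm\"uller space $\Teich$. Stability does not depend on $t$. Fix a square root $\Omega^{1/2}$ of the canonical bundle. The cohomology of $E_t\otimes\Omega^{1/2}$ is locally computed by a square holomorphic matrix, whose determinant defines the divisor
\[
\Theta=\{t:\ H^0(X_t,E_t\otimes\Omega^{1/2})\neq0\},
\]
unless it vanishes identically. In genus zero, $\Theta$ is the zero divisor of the tau-function.

To a Hermitian metric $K$ on $E$ over $X\setminus P$ we attach the difference between its Chern connection and $\nabla$, and its curvature,
\[
\theta_K=(A+K^{-1}\partial_zK)\,dz,\qquad F_K=\partial_{\bar z}\theta_K .
\]
We use the same letter for a form and for its coefficient in a coordinate. The metric is \emph{harmonic} if
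\begin{equation}\label{eq:harm}
F_K=\tfrac12[\theta_K,\theta_K^\dagger],
\end{equation}
where $\dagger$ is the adjoint with respect to $K$. Each stable $E_t$ has a distinguished harmonic metric $K_t$ (Theorem \ref{thm:CDS}), and $\frac12\theta_{K_t}$ is the Higgs field of the non-abelian Hodge correspondence. The Hopf differential $\tr\theta_{K_t}^2=\varphi_t\,(dz+\mu_td\bar z)^2$ is holomorphic on $X_t\setminus P$. It defines a one-form in the variables $t$,
\begin{equation}\label{eq:Xi}
\Xi=-\frac1{2\pi}\int_X\varphi_t\;d_t\mu_t\;dA(z).
\end{equation}

Our main result, Theorem \ref{thm:main}, is the identity of currents
\begin{equation}\label{eq:main}
[\Theta]=\frac1{2\pi i}\,d\Xi+O\big(N^{3/2}\sqrt{\log N}\big).
\end{equation}
Here $N$ bounds the eigenvalues of the Higgs field at one base point, and $\Xi$ is of order $N^2$. The error is uniform over all stable connections with $\Theta\neq\Teich$. The exponents may be resonant, the monodromy may be reducible, and the spectral curve may be singular or non-reduced.

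When $P$ is empty, $\Xi=\partial\mathcal E$, where $\mathcal E$ is the energy of the harmonic metric. The theta divisor then approximates the form $\frac i{2\pi}\partial\bar\partial\mathcal E$, whose positivity is a theorem of Toledo \cite{Tol}. In rank one this reflects the Gaussian growth of Riemann's theta function in the imaginary directions. In genus zero, \eqref{eq:main} comes from an estimate for the tau-function itself, valid for every solution of the Schlesinger equations.

The proof rests on two statements. First, a polynomial gauge transformation brings any Fuchsian system to a form whose coefficients are no larger than its Higgs field. On the time scale $1/N$, the tau-function is then an explicit exponential times a finite determinant taken from a compact analytic family. Second, a metric of small curvature has almost the same spectral curve as the harmonic metric.

Several ingredients are borrowed. The differential identity in Section \ref{sec:harm} goes back to Donaldson \cite{Don85} and Simpson \cite{Sim88}, and the pointwise bound on the Higgs field is Simpson's \cite{Sim90}. The determinant is of the type used in \cite{JM,SW}. Direct images twisted by a spin structure appear in the work of Korotkin \cite{Kor}. The link between WKB analysis and harmonic maps was developed by Katzarkov, Noll, Pandit and Simpson \cite{KNPS} and by Mochizuki \cite{Moc}, for a fixed Higgs field multiplied by a large constant. What we need instead is a comparison that is uniform in the connection and includes the poles.

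\subsection{Outlook}
The following questions are not settled here.
\begin{enumerate}
\item Irregular singularities are not treated. One would expect \eqref{eq:main} to persist with wild harmonic metrics.
\item Our estimates are averaged and do not locate individual zeros. We do not claim that the exponent $3/2$ is sharp.
\item Formula \eqref{eq:main} applies to arbitrary Schlesinger transformations, including those behind Hermite--Pad\'e approximation. We evaluate the main term only for symmetric weights.
\end{enumerate}

\subsection{Outline}
Section \ref{sec:harm} compares harmonic metrics with metrics of small curvature. In Section \ref{sec:tau} we treat Schlesinger systems of any rank, and in Section \ref{sec:genus} we deduce \eqref{eq:main} in any genus. Theorem \ref{thm:shift} gives the limit under iterated Schlesinger transformations, and Theorem \ref{thm:hankel} describes the zeros of \eqref{eq:hankel}.

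\section{Harmonic metrics and a comparison estimate}\label{sec:harm}

Throughout, $t$ stays in a compact set. The positive constants $C$ and $c$ depend on this set, on $r$ and on the auxiliary choices below, but never on the connection.

\subsection{A priori bounds}
Fix on $X\setminus P$ a conformal metric equal to $|d\zeta/\zeta|$ near each puncture, where $\zeta$ is a local coordinate. Fix also a smooth function $s\geq1$ equal to $\log|1/\zeta|$ near the punctures, and a closed disc $\D\subset X\setminus P$. Norms of forms and integrals refer to this conformal metric. Endomorphisms carry the Hilbert--Schmidt norm.

The \emph{slope} of a Hermitian metric $H$ is the largest value, over the punctures, of $\limsup s^{-1}\log\max(\|H\|,\|H^{-1}\|)$, computed in a holomorphic frame of $E$. The \emph{size} $\nu(K)$ of a harmonic metric is the supremum of the spectral radius of $\theta_K$. All harmonic metrics are assumed tame, which means $\nu(K)<\infty$. Then $\tr\theta_K^j$ is a holomorphic $j$-differential with poles of order at most $j$ on $P$. These form a finite-dimensional space, so Newton's identities give
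\begin{equation}\label{eq:size}
\nu(K)\le C\max_{1\le j\le r}\|\tr\theta_K^j\|_{L^2(\D)}^{1/j}.
\end{equation}

We use the following theorem of Corlette, Donaldson and Simpson. It is the case of zero parabolic weights on the connection side in \cite{Sim90}.

\begin{theorem}[\cite{Cor,Don87,Sim90}]\label{thm:CDS}
A stable $(E,\nabla)$ of degree zero has a tame harmonic metric $K$ of slope zero, unique up to a constant factor. At each puncture, the eigenvalues of $\theta_K$ in the frame $d\zeta/\zeta$ tend to those of the residue of $A$.
\end{theorem}

We write $K_t$ for this metric on $E_t$. The graph of $t\mapsto\tr\theta_{K_t}^2$ is a continuous image of the Borel set of all such pairs $(t,K_t)$. By Souslin's theorem the map is Borel, and we need no further regularity in $t$.

\begin{lemma}\label{lem:apriori}
Let $K$ be harmonic and $M\geq\max(2,\nu(K))$. Then
\[
|\theta_K|_K\le CM,\qquad \int_{X\setminus P}(1+\log s)\,|F_K|_K\le CM .
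\]
On compact subsets of $X\setminus P$, the derivative $\partial_z\theta_K$ taken in a flat frame has $L^2$-norm at most $CM$.
\end{lemma}

\begin{proof}
Drop the index $K$, and let $\lambda_a$ be the eigenvalues of $\theta$. In a holomorphic coordinate and a flat frame, \eqref{eq:harm} gives the Bochner identity
\begin{equation}\label{eq:bochner}
\partial_z\partial_{\bar z}|\theta|^2=|\partial_z\theta|^2+|F|^2 .
\end{equation}
Henrici's bound \cite{Hen} on the departure from normality reads
\begin{equation}\label{eq:henrici}
0\le|\theta|^2-\sum_a|\lambda_a|^2\le C|F| .
\end{equation}
On a coordinate disc $|z|<1$ of unit size, $u=|\theta|^2$ therefore satisfies $u_{z\bar z}\geq c(u-CM^2)_+^2$. Comparison with $CM^2+C(1-|z|^2)^{-2}$ shows that $u(0)\le CM^2$. Integrating \eqref{eq:bochner} against a cut-off gives the local $L^2$-bounds on $\partial_z\theta$ and $F$.

It remains to estimate $F$ near a puncture. Use the coordinate $\log\zeta$, and let $\langle\cdot\rangle$ be the mean over the circle with given $s$. The characteristic polynomial of $\theta/M$ is bounded and holomorphic in $\zeta$. Hence $\lambda_a$ differs from its limit $\lambda_a^\infty$ by at most $CMe^{-s/r}$. Put $\epsilon(s)=\langle|\theta|^2\rangle-\sum|\lambda_a^\infty|^2$. By \eqref{eq:bochner}, $\epsilon''\geq4\langle|F|^2\rangle$. Being bounded and convex, $\epsilon$ decreases, and its limit is non-negative by \eqref{eq:henrici}. Thus $4\int_s^\infty(x-s)\langle|F|^2\rangle dx\le\epsilon(s)$. Together with \eqref{eq:henrici}, this gives
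\[
J(s):=\int_s^{2s}\langle|F|\rangle\,dx\le\epsilon(s/2)^{1/2},\qquad
\epsilon(2s)\le \frac{CJ(s)}s+CM^2e^{-s/r}.
\]
Starting from $\epsilon\le CM^2$, we obtain in turn $J\le CM$, then $\epsilon\le CM^2/s$, and then $J\le CMs^{-1/2}$. Summation over dyadic intervals completes the proof.
\end{proof}

\subsection{Comparison of spectral curves}

\begin{proposition}\label{prop:comp}
Let $K$ be a harmonic metric and $H$ any smooth metric on $E|_{X\setminus P}$, both of slope at most $1$. Suppose that $M\geq2$ and
\[
\nu(K)\le M,\qquad |\theta_H|_H\le M,\qquad \int_{X\setminus P}|F_H|_H\le\beta .
\]
Then, for $1\le j\le r$ and for $j=2$,
\[
\|\tr\theta_K^j-\tr\theta_H^j\|_{L^2(\D)}\le CM^{j-1/2}(\beta+\log M)^{1/2}.
\]
\end{proposition}

\begin{proof}
Write $H^{-1}K=e^\sigma$, let $\sigma_1\geq\dots\geq\sigma_r$ be the eigenvalues of $\sigma$, and set $x_{ab}=\sigma_a-\sigma_b$. Matrix entries refer to an $H$-orthonormal eigenbasis of $\sigma$ at the point considered, so that $|Z|_K^2=\sum e^{x_{ab}}|Z_{ab}|^2$. If $D$ is the $(1,0)$-part of the Chern connection of $H$, then
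\[
B:=\theta_K-\theta_H=e^{-\sigma}De^\sigma,\qquad B_{ab}=\frac{1-e^{-x_{ab}}}{x_{ab}}(D\sigma)_{ab},\qquad \partial_{\bar z}B=F_K-F_H .
\]

Let $c_a$ be the value of $\sigma_a$ at the centre of $\D$, and put
\[
\chi(x)=\sum_{a=1}^r\arctan\frac{x-c_a}M,\qquad \chi_a=\chi(\sigma_a).
\]
Thus $|\chi|\le C$ and $0<\chi'\le C/M$. Let $u$ be the trace of a primitive of $\chi$ evaluated at $\sigma$. Then $\partial_zu=\tr(\chi(\sigma)B)$. Differentiating once more, with the divided difference formula for the derivative of $\chi(\sigma)$, we find
\begin{equation}\label{eq:identity}
\partial_{\bar z}\partial_zu=\tr\big(\chi(\sigma)(F_K-F_H)\big)+\sum_{a,b}\kappa_{ab}|B_{ab}|^2,\qquad
\kappa_{ab}=\frac{\chi_a-\chi_b}{1-e^{-x_{ab}}}>0,
\end{equation}
where $\kappa_{ab}=\chi'(\sigma_a)$ if $x_{ab}=0$.

The term to control is $\tr(\chi(\sigma)F_K)$. Let $\Pi_l$ be the projection onto the first $l$ eigenvectors. Since $\tr F_K=0$,
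\[
\tr(\chi(\sigma)F_K)=\sum_{l<r}(\chi_l-\chi_{l+1})\tr(\Pi_lF_K).
\]
Put $L=2\log(Ms)$. The indices with $\sigma_l-\sigma_{l+1}\le L$ contribute at most $CL|F_K|/M$ in absolute value. For the others we use \eqref{eq:harm}, which gives
\[
\tr(\Pi_lF_K)\geq-\tfrac12\sum_{a>l\geq b}e^{x_{ab}}|(\theta_H)_{ab}+B_{ab}|^2 .
\]
Every pair occurring here has $x_{ab}<-L$, and its total weight in the sum over $l$ is at most $\chi_b-\chi_a$. For such a pair, $(\chi_b-\chi_a)e^{x_{ab}}\le\kappa_{ab}$. From $\frac12|y+B|^2\le\frac34|B|^2+\frac32|y|^2$ we see that these indices contribute at least $-\frac34\sum\kappa_{ab}|B_{ab}|^2-Ce^{-L}M^2$. So \eqref{eq:identity} yields
\[
\partial_{\bar z}\partial_zu\geq\frac14\sum_{a,b}\kappa_{ab}|B_{ab}|^2-C\Big(|F_H|+\frac{\log(Ms)}M|F_K|+\frac1{s^2}\Big).
\]

By Lemma \ref{lem:apriori}, the bracket has integral at most $C(\beta+\log M)$. The bound on the slopes gives $\limsup|u|/s\le C$ at each puncture. Hence there are arbitrarily small circles around it on which $\frac d{ds}\langle u\rangle\le C$. Integrating over the complement of the corresponding discs, we obtain
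\begin{equation}\label{eq:gain}
\int_{X\setminus P}\sum_{a,b}\kappa_{ab}|B_{ab}|^2\le C(\beta+\log M).
\end{equation}

In a flat frame we have $\theta_K+\theta_K^\dagger=K^{-1}dK$, and likewise for $H$. Both metrics therefore vary by factors of at most $e^{CM}$ over $\D$, and $|\sigma_a-c_a|\le CM$ there by the min-max principle. It follows that on $\D$
\[
|\chi_a-\chi_b|\geq\frac cM\min(1,|x_{ab}|),\qquad\text{so that}\qquad \kappa_{ab}\geq\frac cM\min(1,e^{x_{ab}}).
\]
Split $B=B'+B''$, where $B'$ contains the entries with $x_{ab}\geq0$. By \eqref{eq:gain},
\[
\int_\D|B'|_H^2+|B''|_K^2\le CM(\beta+\log M).
\]
Both $|B'|_H$ and $|B''|_K$ are at most $|\theta_K|_K+|\theta_H|_H\le CM$. Consider $Z=\theta_H+B'=\theta_K-B''$. Then
\[
|\tr Z^j-\tr\theta_H^j|\le CM^{j-1}|B'|_H,\qquad |\tr Z^j-\tr\theta_K^j|\le CM^{j-1}|B''|_K,
\]
and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:size}
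\textup{(a)} Let $H$ and $K$ have slope at most $1$, with $K$ harmonic. If $M\geq2$ bounds both $|\theta_H|_H$ and $\int|F_H|_H$, then $\nu(K)\le CM$.

\textup{(b)} For a stable connection, $\nu(K_t)\le C(1+\nu(K_{t^0}))$ for all $t,t^0$ in a compact set.
\end{corollary}

\begin{proof}
For (a), assume that $\nu=\nu(K)>M$ and apply the proposition with $\nu$ in place of $M$. By \eqref{eq:size}, some $j$ satisfies $\nu^j\le CM^j+C\nu^{j-1/2}(M+\log\nu)^{1/2}$. This forces $\nu\le CM$.

For (b) we may work within one family $\mu_t$. Regard $K=K_{t^0}$ as a metric $H$ on $E_t$. Then $\theta_H$ is the $(1,0)$-part of $\theta_K+\theta_K^\dagger$ in the new complex structure. Near $P$ nothing changes, and elsewhere $|F_H|\le C(|\partial_z\theta_K|+|F_K|+|\theta_K|)$. Lemma \ref{lem:apriori} shows that (a) applies with $M=C(1+\nu(K))$.
\end{proof}

\section{Linear problems of bounded size and the tau-function}\label{sec:tau}

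In this section $X=\mathbb P^1$ and $P=\{t_1,\dots,t_k,\infty\}$. We consider the linear problem
\begin{equation}\label{eq:lax}
\partial_zY=AY,\qquad \partial_{t_i}Y=-\frac{A_i}{z-t_i}Y,\qquad A=\sum_{i=1}^k\frac{A_i}{z-t_i},
\end{equation}
for $r\times r$ matrices. Its compatibility conditions are the Schlesinger equations, and its tau-function is defined by
\[
\partial_{t_i}\log\mathcal T=\tfrac12\Res_{z=t_i}\tr A^2 .
\]
By the theorems of Miwa and Malgrange \cite{Miw,Mal,Bol}, $\mathcal T$ is holomorphic on the universal cover of the configuration space, its divisor is $\Theta$, and the $A_i$ are holomorphic off $\Theta$.

\begin{theorem}\label{thm:tau}
Let $U\Subset U'$ be relatively compact polydiscs in the configuration space, and let $N\geq2$. Suppose that for every $t\in U'\setminus\Theta$ the system carries a harmonic metric of slope at most $1$ and size at most $N$, and that
\[
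h_i(t)=\tfrac12\Res_{z=t_i}\tr\theta^2
\]
is Borel, where $\theta$ is the form attached to this metric. Let $\mathbb B\subset U$ be a disc of radius $\varrho\geq1/N$ on which only $t_i$ varies, not contained in $\Theta$. Then $\mathcal T$ has at most $C\varrho^2N^2$ zeros on $\mathbb B$, and
\[
\int_{\mathbb B}|\partial_{t_i}\log\mathcal T-h_i|\,dA\le C\varrho^2N^{3/2}\sqrt{\log N}.
\]
The constant depends only on $r$, $U$ and $U'$.
\end{theorem}

The residues $A_i(t)$ are not bounded in terms of $N$, since they have poles on $\Theta$. We therefore begin by changing the gauge.

\subsection{Models}
Put $\mathsf p(z)=\prod(z-t_i)$, and fix $\ell_0$ such that $\D$ and all the $t_i$ lie in $|z|<\ell_0-1$. A \emph{model of size $M$} is a matrix $R\in GL_r(\C[z])$ with $\deg R^{\pm1}\le d_0$ such that, for
\[
\wt A=RAR^{-1}+R'R^{-1},
\]
the polynomial $\mathsf p\wt A$ has degree at most $d_0$ and coefficients bounded by $M$. The integer $d_0\geq k$ depends only on $r$ and $k$, and is fixed in the proof of Lemma \ref{lem:model}.

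We twice use the following remark. Suppose that one free module of sections is contained in another, with a one-dimensional quotient supported at a point $a$. Then any basis of the first is turned into a basis of the second by a constant \emph{unitary} matrix, followed by division of the first vector by a coordinate vanishing at $a$.

\begin{lemma}\label{lem:spectral}
Let $K$ be a harmonic metric of slope at most $1$. A model of size $M\geq\max(2,\nu(K))$ satisfies
\[
\|\tr\wt A^j-\tr\theta_K^j\|_{L^2(\D)}\le CM^{j-1/2}\sqrt{\log M}
\]
for $1\le j\le r$ and for $j=2$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of germs at $\infty$. The module $R\mathcal O^r$ contains $z^{-d_0}\mathcal O^r$ with codimension $rd_0$. By the remark, applied along a composition series, it equals $S\mathcal O^r$ with
\[
S=z^{-d_0}\prod_{l=1}^{rd_0}V_l\diag(z,1,\dots,1),\qquad V_l\ \text{unitary}.
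\]
The matrices $S^{\pm1}$ and their derivatives are bounded on $\ell_0\le|z|\le2\ell_0$. Moreover, $S^{-1}R$ is holomorphic and invertible on $\mathbb P^1\setminus\{0\}$. So the matrix $S^{-1}\wt AS-S^{-1}S'$ is holomorphic on $|z|\geq\ell_0$ and vanishes at $\infty$. By the maximum principle it is bounded by $CM/|z|$ there.

In the gauge of the model, let $H=\mathbf 1$ for $|z|\le\ell_0$ and $H=(SS^*)^{-1}$ for $|z|\geq2\ell_0$, with a fixed convex interpolation in between. Then $H$ has slope zero, $|\theta_H|\le CM$ and $\int|F_H|\le C$. Since $\theta_H=\wt A$ on $\D$, Proposition \ref{prop:comp} applies.
\end{proof}

\begin{lemma}\label{lem:model}
If a Fuchsian system has a harmonic metric of slope at most $1$ and size at most $N$, where $N\geq2$, then it has a model of size $CN$.
\end{lemma}

\begin{proof}
The operator $\mathcal Dv=\mathsf p\,(v'-Av)$ preserves $\C[z]^r$. Choose $v$ of degree less than $r$ such that $v,\mathcal Dv,\dots,\mathcal D^{r-1}v$ are independent. This is possible by prescribing the jet of $v$ at a regular point. The determinant of these vectors has bounded degree. Hence some circle $|z|=\ell$, with $\ell_0\le\ell\le C$, is at distance at least $1$ from its zeros. Write
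\[
\mathcal D^rv=\sum_{j=1}^rc_j(z)\,\mathcal D^{r-j}v,\qquad M=1+\max_j\max_{|z|=\ell}|c_j|^{1/j}.
\]
In the frame $\mathbf f=(M^{-j}\mathcal D^jv)_{0\le j<r}$ we have $\mathcal D=\mathsf p\,\partial_z+\Gamma$. The matrix $\Gamma$ is $O(M)$ on the circle and has characteristic polynomial $\lambda^r-\sum c_j\lambda^{r-j}$.

The module spanned by $\mathbf f$ has bounded codimension in $\C[z]^r$. By the remark, $\C[z]^r$ has a basis $\mathbf fS$, where $S$ is a product of boundedly many factors
\[
V\diag\Big(\frac{1+|a|}{z-a},1,\dots,1\Big),
\]
with $V$ unitary and $a$ a zero of the determinant. The matrices $S^{\pm1}$ and $S'$ are bounded on the circle. Put $R=(\mathbf fS)^{-1}\in GL_r(\C[z])$. Then
\[
-\mathsf p\wt A=S^{-1}\Gamma S+\mathsf pS^{-1}S' .
\]
This is a polynomial, because $\mathcal D$ preserves $\C[z]^r$. Its degree and those of $R^{\pm1}$ are bounded by construction, which fixes $d_0$. It is $O(M)$ on the circle, so we have a model of size $CM$.

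We may assume that $M$ exceeds both $N$ and a large constant. At some point of the circle, $\Gamma$ has spectral radius at least $cM$, so $|\tr\Gamma^j|\geq cM^j$ for some $j\le r$. The polynomial $\tr(-\mathsf p\wt A)^j$ differs from $\tr\Gamma^j$ by $O(M^{j-1})$ on the circle. Equivalence of norms and Lemma \ref{lem:spectral} now give
\[
cM^j\le\|\tr\wt A^j\|_{L^2(\D)}\le CN^j+CM^{j-1/2}\sqrt{\log M}.
\]
Hence $M\le CN$.
\end{proof}

\subsection{The tau-function on the fast time scale}
Let only one pole move. We call its position $t$ and its residue $A_1$.

\begin{lemma}\label{lem:local}
Suppose that $t^0\notin\Theta$, and that the system at $t^0$ has a model of size $M\geq2$. On the disc $|t-t^0|<2c/M$ there are a holomorphic family $\wt A(t)$ and a holomorphic function $f$ with the following properties.
\begin{enumerate}
\item For $t\notin\Theta$, the matrix $\wt A(t)$ comes from a model of size $CM$.
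\item $\partial_t\log\mathcal T=\frac12\Res_{z=t}\tr\wt A^2+\partial_t\log f$.
\item On $|t-t^0|<c/M$, the function $f$ has at most $C$ zeros, and $\int|\partial_t\log f|\,dA\le C/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\wt A_1$ be the residue of $\wt A$ at $t$, and put $B=-A_1/(z-t)$ and $\wt B=-\wt A_1/(z-t)$. We evolve $\wt A$ by
\[
\partial_t\wt A=\partial_z\wt B+[\wt B,\wt A].
\]
This is a closed system of ODEs for the residues and the polynomial part of $\wt A$. Its right-hand side is homogeneous and quadratic in these unknowns. In the variable $u=M(t-t^0)$, the equations for $\wt A/M$ therefore depend holomorphically on $1/M$, including at $0$. For small $c$ their solution is bounded and holomorphic on $|u|\le4c$.

Define $\Psi$ and $\wt\Psi$ by $\partial_t\Psi=B\Psi$ and $\partial_t\wt\Psi=\wt B\wt\Psi$, with the value $\mathbf 1$ at $t^0$. For $\Psi$ we integrate along a path avoiding $\Theta$. Both are holomorphic for $z$ outside the disc, and are $\mathbf 1+O(1/z)$ at infinity. The matrix
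\[
R(z,t)=\wt\Psi\,R(z,t^0)\,\Psi^{-1}
\]
transforms $A(t)$ into $\wt A(t)$. It satisfies
\[
(\partial_t+\partial_z)R=(\wt A+\wt B)R-R(A+B),
\]
whose coefficients are holomorphic at $z=t$. So $R$ extends to an entire invertible matrix. The growth of $R^{\pm1}$ at infinity is $O(z^{d_0})$, which proves (1).

Let $\Pi_\pm$ be the projections of $\C((1/z))^r$ onto $\mathcal L_+=\C[z]^r$ and $\mathcal L_-=z^{-1}\C[[1/z]]^r$. Put
\[
W(t)=R(t)\mathcal L_-=\wt\Psi(t)W(t^0),\qquad \mathcal L_0=z^{-d_0}\mathcal L_-\subset W(t)\subset z^{d_0}\mathcal L_- .
\]
Since $R\mathcal L_+=\mathcal L_+$, the map $\Pi_-:W(t)\to\mathcal L_-$ is bijective for $t\notin\Theta$. Its inverse is $R\Pi_-R^{-1}$. Define
\[
f(t)=\det\big(\Pi_-\wt\Psi(t):W(t^0)/\mathcal L_0\to\mathcal L_-/\mathcal L_0\big),
\]
using an orthonormal basis of $W(t^0)/\mathcal L_0$ inside $z^{d_0}\mathcal L_-/\mathcal L_0\cong\C^{2rd_0}$. This function is holomorphic on the whole disc, and $f(t^0)\neq0$. Taking traces on $\mathcal L_-/\mathcal L_0$, we find
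\[
\partial_t\log f=\tr(\Pi_-\wt BR\Pi_-R^{-1})=-\tr(\Pi_-\wt BR\Pi_+R^{-1}),
\]
because $\Pi_-\wt B$ is nilpotent on this space. The operator $-\Pi_-\wt BR\Pi_+R^{-1}$ is the composition of
\[
y\mapsto\xi=\wt A_1\,(R\,\Pi_+R^{-1}y)\big|_{z=t}\in\C^r\qquad\text{and}\qquad\xi\mapsto\frac\xi{z-t}.
\]
Composed in the opposite order, these maps give the matrix $\wt A_1R\,(R^{-1})'|_{z=t}$. Hence
\[
\partial_t\log f=-\tr(\wt A_1R'R^{-1})|_{z=t}=\tfrac12\Res_{z=t}\big(\tr A^2-\tr\wt A^2\big),
\]
where the last step uses $RAR^{-1}=\wt A-R'R^{-1}$. This proves (2).

Finally, $f$ is a fixed holomorphic function of $u$ and of finitely many parameters. These are the initial poles, the number $1/M$, the initial coefficients of $\wt A/M$, and the chosen basis. They range over a compact set, so (3) follows from Lemma \ref{lem:family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
By Lemma \ref{lem:model}, every point of $U'\setminus\Theta$ has a model of size $M=CN$. Cover $\mathbb B$ by $O(\varrho^2N^2)$ discs of radius $c/M$ with centres off $\Theta$, and apply Lemma \ref{lem:local} on each. The zeros of $\mathcal T$ there are those of $f$, which gives the first assertion.

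The function $\mathsf p^2(\tr\wt A^2-\tr\theta^2)$ is a polynomial of bounded degree. Lemma \ref{lem:spectral} therefore shows that, off $\Theta$,
\[
\Big|\tfrac12\Res_{z=t_i}\tr\wt A^2-h_i\Big|\le CN^{3/2}\sqrt{\log N}.
\]
The terms $\partial_t\log f$ contribute $O(\varrho^2N)$ in total.
\end{proof}

\begin{corollary}
Consider a solution of the Schlesinger equations with $\|A_i(t^0)\|\le N$, where $N\geq2$, whose residues have no common invariant subspace. Let $h_i=\frac12\Res_{z=t_i}\tr\theta_{K_t}^2$. On each compact subset of the universal cover of the configuration space,
\[
\|\partial_{t_i}\log\mathcal T-h_i\|_{L^1}\le CN^{3/2}\sqrt{\log N},
\]
with $C$ independent of the solution.
\end{corollary}

\begin{proof}
A subbundle of $\mathcal O^r$ has degree at most zero, with equality only if it is constant. So the connection is stable. Corollary \ref{cor:size}, with $H=\mathbf 1$ at $t^0$, gives $\nu(K_t)\le CN$. Now use Theorem \ref{thm:tau} and Fubini's theorem.
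\end{proof}

If the residues do have a common invariant subspace, then $\mathcal T$ is the product of the tau-functions of the irreducible diagonal blocks. The corollary applies to each factor, so it covers every solution.

\section{Curves of arbitrary genus}\label{sec:genus}

We first check that $d\Xi$ is intrinsic. Take two holomorphic families $\mu_t$ describing the same curves. Their variations differ by $\bar\partial$ of a vector field that is holomorphic near $P$ and vanishes on $P$. By the residue theorem, the two forms \eqref{eq:Xi} differ by $\sum c_i\,d\log a_i(t)$. Here $a_i$ is the derivative of the change of local coordinate at the $i$th puncture, and $\pm c_i$ is the leading coefficient of $\frac12\tr\theta_{K_t}^2$ there. By Theorem \ref{thm:CDS}, $c_i$ is constant. So $d\Xi$ is a well-defined current on $\Teich$.

\begin{theorem}\label{thm:main}
Fix $g,k,r$, a point $t^0\in\Teich$ and a compact set $\mathcal K\subset\Teich$. There is a constant $C$ with the following property. Let $(E,\nabla)$ be any stable connection of rank $r$ and degree zero with $\Theta\neq\Teich$, and let $N\geq\max(2,\nu(K_{t^0}))$. Then, for every test form $\alpha$ supported in $\mathcal K$,
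\[
\Big|\Big\langle[\Theta]-\frac1{2\pi i}\,d\Xi,\ \alpha\Big\rangle\Big|\le C\,\|\alpha\|_{C^1}\,N^{3/2}\sqrt{\log N}.
\]
Moreover, for any sequence of such connections with $N\to\infty$, the currents $N^{-2}[\Theta]$ have locally bounded mass, and every weak limit has locally bounded coefficients.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:size}(b), $\nu(K_t)\le CN$ near $\mathcal K$. The statement is local, so we work near one curve $X$. Choose a generic meromorphic function $\phi:X\to\mathbb P^1$ of degree $2g+1$. Its ramification divisor $Z$ is reduced and disjoint from $P$, and $\phi$ takes distinct finite values $t_i$ on $Z\cup P$.

Move these values by the diffeomorphisms $z+\sum(t_i-\mathring t_i)\eta_i(z)$, where $\mathring t_i$ are the initial values and $\eta_i$ is a cut-off equal to $1$ near $\mathring t_i$. Their Beltrami coefficients pull back to a holomorphic family $\mu_t$ on $X$, which vanishes near $Z\cup P$. This defines a holomorphic map $\mathsf c$ from a polydisc to $\Teich$.

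For a quadratic differential $\varphi$ holomorphic off $P$, the residue theorem gives
\begin{equation}\label{eq:rauch}
-\frac1\pi\int_X\varphi\;\partial_{t_i}\mu_t\;dA=\Res_{z=t_i}\phi_*\varphi ,
\end{equation}
where $\phi_*\varphi$ is the sum of $\varphi/(d\phi)^2$ over the fibre. Suppose that $\varphi$ has at most simple poles and that all these residues vanish. Then $\varphi$ is holomorphic and vanishes on $Z$. Since $\deg Z=6g>4g-4$, it is zero. Thus $\mathsf c$ is a submersion.

Put $L=\Omega^{1/2}\otimes\phi^*\mathcal O(1)$. The differential of $\phi$ identifies $L^2$ with $\mathcal O(Z)$. So $L$ carries a logarithmic connection with monodromy $\pm1$, and a flat metric off $Z$. The direct image
\[
\mathcal V_t=\phi_*(E_t\otimes L)
\]
is an isomonodromic family of logarithmic connections on $\mathbb P^1$, with poles $t_i$. The cohomology of $\mathcal V_t(-1)$ is that of $E_t\otimes\Omega^{1/2}$. Hence $\mathcal V_t$ has degree zero, and it is trivial off $\mathsf c^{-1}\Theta$. It therefore gives a solution of \eqref{eq:lax} whose tau-function has divisor $\mathsf c^*\Theta$.

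The direct image of the metric of $E_t\otimes L$ is harmonic, since \eqref{eq:harm} is conformally invariant. Its size is at most $CN$. Its slope is zero at $\phi(P)$ and at $\infty$. At a branch point, the vectors of a local frame have squared norms comparable to $1$ or to $|z-t_i|^{\pm1/2}$, so the slope is $\frac12$. Theorem \ref{thm:tau} thus applies. By \eqref{eq:rauch}, $\sum h_i\,dt_i$ is the form \eqref{eq:Xi} of our family. So, on a smaller polydisc,
\[
\|\partial\log\mathcal T-\Xi\|_{L^1}\le CN^{3/2}\sqrt{\log N}.
\]

By the Poincar\'e--Lelong formula, $[\mathsf c^*\Theta]=\frac1{2\pi i}d(\partial\log\mathcal T)$. Write $\mathsf c$ locally as the projection of a product. Testing against $\mathsf c^*\alpha\wedge\alpha'$, where $\alpha'$ is a compactly supported form of top degree and integral one on the fibre, gives the estimate.

The count of zeros in Theorem \ref{thm:tau} bounds the mass of $N^{-2}[\mathsf c^*\Theta]$ in a polydisc of radius $\varrho\geq1/N$ by a constant times its volume. As the currents are positive, this gives the last assertion.
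\end{proof}

\begin{corollary}
Let $g\geq2$, and let $\rho:\pi_1(X)\to GL_r(\C)$ be irreducible, with $\Theta\neq\Teich$. Let $\mathcal E(t)=\frac1{2\pi}\int|\theta_{K_t}|^2$ be the energy of its harmonic metric, and put $\mathcal E_0=2+\mathcal E(t^0)$. Then, uniformly in $\rho$ and in the sense of Theorem \ref{thm:main},
\[
[\Theta]=\frac i{2\pi}\,\partial\bar\partial\mathcal E+O\big(\mathcal E_0^{3/4}\sqrt{\log\mathcal E_0}\big).
\]
\end{corollary}

\begin{proof}
Norm equivalence for the differentials $\tr\theta^j$ gives $\nu(K_{t^0})^2\le C\mathcal E(t^0)$. The metric $K_t$ minimises the energy. So the derivative of $\mathcal E$ is computed by varying the conformal structure alone, and this classical first variation formula reads $\partial\mathcal E=\Xi$; see \cite{Tol}.
\end{proof}

\section{Schlesinger transformations and Strebel differentials}\label{sec:shift}

We now fix the monodromy and let the exponents grow. Choose integers
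\[
w_1>\dots>w_r,\qquad w_a=-w_{r+1-a},\qquad |w|^2=\sum w_a^2,
\]
where $r\geq2$, and integers $m_i\geq0$, not all zero, attached to the punctures $p_i$. When $m_i>0$, choose near $p_i$ a full flag $\mathcal F^i$ of invariant subbundles, and a holomorphic frame $\mathbf f_1,\dots,\mathbf f_r$ adapted to it. Let $E_n$ be the bundle obtained from $E$ by replacing these frames with $\zeta^{-nm_iw_a}\mathbf f_a$. It has degree zero, and $\nabla$ still has simple poles on it. We denote its divisor by $\Theta_n$ and its form \eqref{eq:Xi} by $\Xi_n$.

A pair $(G,\mathcal F)$ on $X_t$ is called \emph{admissible} if it has the following properties.
\begin{enumerate}
\item The function $G\geq0$ equals $-m_i\log|\zeta|+O(1)$ at each $p_i$ with $m_i>0$. Elsewhere it is continuous, and it is harmonic off its zero set $\Sigma$, which is a finite graph.
\item The differential $q=(2\partial G)^2$ extends meromorphically to $X_t$. Its poles lie in $P$, and those on $\Sigma$ are simple.
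\item $\mathcal F$ is a flat full flag on $X_t\setminus(\Sigma\cup P)$, equal to $\mathcal F^i$ near $p_i$ when $m_i>0$. Along each edge of $\Sigma$, the flags on the two sides are in general position.
\end{enumerate}
Let $\widehat X$ be the double cover on which $\sqrt q$ is single-valued, and put $\omega_\delta=\frac1{2\pi i}\oint_\delta\sqrt q$ for a cycle $\delta$ on it. These periods are real. Finally, let $\Xi_q=-\frac1\pi\int q\,d_t\mu_t\,dA$.

\begin{theorem}\label{thm:shift}
Suppose that $E_n$ is stable and $\Theta_n\neq\Teich$ for all large $n$. Suppose also that an admissible pair exists for almost every $t$ in an open set. On this set,
\[
\frac1{n^2}[\Theta_n]\longrightarrow\frac{|w|^2}2\cdot\frac1{2\pi i}\,d\Xi_q,
\]
and the limit has locally bounded coefficients. Wherever $q$ depends smoothly on $t$, has simple zeros and has poles of constant orders,
\begin{equation}\label{eq:periods}
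\frac1{2\pi i}\,d\Xi_q=\sum_jd\omega_{a_j}\wedge d\omega_{b_j},
\end{equation}
where $(a_j,b_j)$ is a symplectic basis of $H_1(\widehat X)$.
\end{theorem}

\begin{proof}
Fix $t$ and an admissible pair. In this part of the proof, constants may depend on both. We construct a metric on $E_n$ with small curvature.

Let $\Sigma_0$ consist of the punctures and the zeros of $q$ lying on $\Sigma$. Near any other point of $\Sigma$ we have $G=|\xi|$ with $\xi$ harmonic, and the two flags split $E$ into flat lines $\mathcal F_a^+\cap\mathcal F_{r+1-a}^-$. For small $\varepsilon>0$, let $\eta$ be a standard cut-off, equal to $0$ within distance $\varepsilon$ of $\Sigma_0$ and to $1$ beyond distance $2\varepsilon$. Put $\psi=\eta G$.

Choose a smooth metric $H_0$ on $E$ over all of $X$ with two properties. Near the edges, outside the $\varepsilon/2$-neighbourhood of $\Sigma_0$, the above lines are orthogonal. Near each puncture off $\Sigma$, a holomorphic frame adapted to $\mathcal F$ is orthonormal. Split $\mathcal F$ into $H_0$-orthogonal lines, and define $H_n$ by multiplying $H_0$ by $e^{-2nw_a\psi}$ on the $a$th line. Since $w_a=-w_{r+1-a}$, this factor equals $e^{-2nw_a\eta\xi}$ on both sides of an edge. So $H_n$ is smooth, and it has slope zero on $E_n$.

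In the orthogonal splitting, $\nabla$ and $\bar\partial$ are upper triangular. The rescaling multiplies the norm of an entry $(a,b)$ with $a<b$ by $e^{-n(w_a-w_b)\psi}\le e^{-n\psi}$. It adds $-2n\,\partial\psi\diag(w)$ to the diagonal part of the Chern connection. Consequently,
\begin{align*}
\theta_{H_n}&=-2n\,\partial\psi\diag(w)+O_\varepsilon(1),\\
F_{H_n}&=-2n\,\psi_{z\bar z}\diag(w)+O_\varepsilon\big(1+n|\partial\psi|e^{-n\psi}\big),
\end{align*}
where $\psi$ is read as $\eta\xi$ in the diagonal terms along the edges. Near the punctures, $H_n$ is either flat or equal to $H_0$.

The function $\psi_{z\bar z}$ is supported in the annuli where $\eta$ varies. There $G=O(\varepsilon^{1/2})$ and $\nabla G=O(\varepsilon^{-1/2})$, so its integral in absolute value is $O(\varepsilon^{1/2})$. The term $|\partial\psi|e^{-n\psi}$ tends to zero in $L^1$ on compact sets by dominated convergence. For large $n$ we thus have
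\[
|\theta_{H_n}|\le Cn,\qquad\int|F_{H_n}|\le Cn\,\varepsilon^{1/2},
\]
with $C$ independent of $\varepsilon$.

Let $K^{(n)}$ be the harmonic metric of $E_n$. Corollary \ref{cor:size}(a) gives $\nu(K^{(n)})\le Cn$. Taking $\D$ disjoint from $\Sigma$, Proposition \ref{prop:comp} gives
\[
\limsup_{n\to\infty}\big\|n^{-2}\tr\theta_{K^{(n)}}^2-|w|^2q\big\|_{L^2(\D)}\le C\varepsilon^{1/4}.
\]
Letting $\varepsilon\to0$, we see that $n^{-2}\Xi_n\to\frac12|w|^2\,\Xi_q$ at $t$. By Corollary \ref{cor:size}(b), the forms $n^{-2}\Xi_n$ are locally uniformly bounded, so they converge in $L^1_{\rm loc}$. Theorem \ref{thm:main}, with $N=Cn$, now gives the limit and the bound on its coefficients.

It remains to prove \eqref{eq:periods}, a computation in the spirit of \cite{BKN}. Trivialise the family smoothly, so that the zeros of $q$ stay fixed, $\mu_t$ vanishes near them and near $P$, and $\mu_t=0$ at the point considered. The form $v=\sqrt q\,(dz+\mu_td\bar z)$ is closed on the fixed surface $\widehat X$, and its residues are constant. Its derivatives $\partial_1v$ and $\partial_2v$ in two real directions are therefore smooth closed forms, and
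\[
\int_{\widehat X}\partial_1v\wedge\partial_2v=-2i\int_X(\partial_1q\,\partial_2\mu-\partial_2q\,\partial_1\mu)\,dA=2\pi i\,d\Xi_q(\partial_1,\partial_2).
\]
Riemann's bilinear relation turns this into \eqref{eq:periods}.
\end{proof}

For flags in general position, the limit does not depend on the monodromy at all.

\begin{corollary}
Let all $m_i$ be positive, let the monodromy be irreducible, and let $\Theta_n\neq\Teich$ for large $n$. Suppose that the flags $\mathcal F^i$ are in general position when transported along any simple arc between punctures that is not homotopic into a puncture. Then, on all of $\Teich$,
\[
\frac1{n^2}[\Theta_n]\longrightarrow\frac{|w|^2}2\sum_jd\omega_{a_j}\wedge d\omega_{b_j},
\]
where the periods are those of the Strebel differential with leading coefficients $m_i^2$.
\end{corollary}

\begin{proof}
By Strebel's theorem \cite[\S23]{Str}, there is a unique $q$, with leading terms $m_i^2d\zeta^2/\zeta^2$, whose critical graph cuts $X_t$ into discs centred at the $p_i$. On the $i$th disc, let $G$ be $m_i$ times the Green function, and continue $\mathcal F^i$. The arcs dual to the edges satisfy the hypothesis, so this pair is admissible. On the top-dimensional cells of the ribbon graph decomposition, $q$ has simple zeros and depends smoothly on $t$, and the other cells have measure zero \cite{Str,Kon}.
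\end{proof}

Up to normalisation, this limit is the symplectic form of Kontsevich's combinatorial model of the moduli space \cite{Kon,BK}.

\section{The Hankel determinants of the elliptic orthogonal polynomials}\label{sec:hankel}

We return to \eqref{eq:hankel}. Let $e_1,e_2,e_3$ be the values of $\wp$ at $\frac12,\frac\tau2,\frac{1+\tau}2$. They are collinear exactly when $\tau$ lies on an edge of the Farey tessellation of the upper half-plane $\mathbb H$.

Inside a Farey triangle we use some classical facts \cite{Kuz,Str}. The continuum of least capacity containing the $e_j$ is a tripod inside their convex hull, with legs $L_j$ joining a point $b$ to $e_j$. Its Green function $G$ satisfies
\[
(2\partial G)^2=\frac{(x-b)\,dx^2}{(x-e_1)(x-e_2)(x-e_3)}.
\]
The harmonic measures $\omega_j$ of the legs, seen from infinity, are smooth coordinates. They map the Farey triangle bijectively onto the simplex $\omega_j>0$, $\omega_1+\omega_2+\omega_3=1$.

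\begin{theorem}\label{thm:hankel}
Let $\Delta_n$ be either $\Delta_n^{\rm ev}$ or $\Delta_n^{\rm odd}$. The measures $n^{-2}\sum_{\Delta_n(\tau)=0}\delta_\tau$ converge vaguely on $\mathbb H$ to an absolutely continuous measure. This measure vanishes on the Farey triangles with a vertex at $\infty$. On every other Farey triangle it equals $|d\omega_1\wedge d\omega_2|$, and has mass $\frac12$.
\end{theorem}

\begin{proof}
Put $x=\wp(z)$ and $y=\wp'(z)$, and let $\mathsf w=1/y$ in the even case and $\mathsf w=y$ in the odd case. The generating function of the moments is
\[
\mathcal C(x)=\oint_\gamma\frac{\mathsf w(\xi)\,d\xi}{x-\xi}.
\]
Integration by parts shows that $y^2(\mathcal C'-\mathcal C\,\mathsf w'/\mathsf w)$ is a polynomial. Hence
\[
Y=\begin{pmatrix}1&\mathcal C\\0&1\end{pmatrix}\begin{pmatrix}\mathsf w^{1/2}&0\\0&\mathsf w^{-1/2}\end{pmatrix}
\]
solves a Fuchsian system on $E=\mathcal O^2$, with exponents $\pm\frac14$ at the $e_j$ and $\pm\frac34$ at $\infty$. Under continuation, $\mathcal C$ changes by integer multiples of $2\pi i\,\mathsf w$. So the family is isomonodromic over $\Teich=\mathbb H$.

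Take $w=(1,-1)$, $m_\infty=1$ and all other $m_i=0$. At infinity take the frame $\mathbf f_1=(\mathcal C,1)^T$, $\mathbf f_2=(1,0)^T$. The vector $\mathbf f_2$ spans an invariant subbundle of $E_n$ of degree $-n$. The only other line invariant near $\infty$ is spanned by $\mathbf f_1$, and it is not single-valued. So $E_n$ is stable for $n\geq1$.

The connecting homomorphism of
\[
0\to\mathcal O(-n-1)\to E_n(-1)\to\mathcal O(n-1)\to0
\]
sends a polynomial $Q$ of degree less than $n$ to the first $n$ coefficients of negative powers in $Q\mathcal C$. This is the Hankel matrix, so $\Theta_n$ is the divisor of $\Delta_n$. It is not all of $\mathbb H$, because $\Delta_n>0$ on the imaginary axis.

Now let $\tau$ lie inside a Farey triangle. The preimage of the tripod is a deformation retract of the punctured torus. If $\widehat L_j$ is the lift of $L_j$ joining the two points over $b$, then in homology
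\[
\gamma=\sum_jc_j\widehat L_j,\qquad c_j\in\mathbb Z,\qquad c_1+c_2+c_3=0 .
\]
Thus $\mathcal C$ is holomorphic off the tripod, and its jump across $L_j$ is a non-zero multiple of $c_j\mathsf w$.

If no $c_j$ vanishes, the Green function of the tripod and the line spanned by $\mathbf f_1$ form an admissible pair. The cycles around $L_1$ and $L_2$ form a basis of $H_1(\widehat X)$, with periods $\pm\omega_1$ and $\pm\omega_2$. Theorem \ref{thm:shift} gives the density $|d\omega_1\wedge d\omega_2|$, and the simplex has area $\frac12$.

If some $c_j$ vanishes, then $\gamma=\pm(\widehat L_i-\widehat L_l)$ for the other two indices, because $\gamma$ is primitive. As the tripod lies in the convex hull, this is the lift of the segment $[e_i,e_l]$. The Green function of this segment gives an admissible pair. Its double cover has genus zero, so the density vanishes.

It remains to decide which case occurs. On the imaginary axis, $\gamma$ is the lift of $[e_2,e_3]$, and $e_1$ is not on this segment. The class of the lift therefore stays the same in the adjacent Farey triangles. By modular covariance, in any Farey triangle the three segments lift to the classes $\pm(c\tau+d)$, where $-d/c$ runs through the vertices. So $\gamma$ is one of them exactly when $\infty$ is a vertex. The edges carry no mass, since the limit has locally bounded density.
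\end{proof}

For $n=2$, the determinant $\Delta_2^{\rm ev}$ is a multiple of the derivative of the Eisenstein series of weight two. Chen and Lin \cite{CL} proved that this derivative has no zero in the triangles with a vertex at $\infty$, and exactly one in each of the others. Theorem \ref{thm:hankel} shows that the same dichotomy governs the leading order as $n\to\infty$.

\appendix
\section{A uniform bound for analytic families}

The following lemma is well known in connection with the Bautin ideal; compare \cite{FN}.

\begin{lemma}\label{lem:family}
Let $\Lambda\subset\C^m$ be compact, and let $f(u,\lambda)$ be holomorphic near $\{|u|\le2\}\times\Lambda$. There is a constant $C$ such that, whenever $\lambda\in\Lambda$ and $f(\cdot,\lambda)\not\equiv0$, this function has at most $C$ zeros in $|u|\le1$, and
\[
\int_{|u|\le1}|\partial_uf/f|\,dA\le C .
\]
\end{lemma}

\begin{proof}
Write $f=\sum a_j(\lambda)u^j$ and fix $\lambda_0\in\Lambda$. The germs of the $a_j$ at $\lambda_0$ generate an ideal, which is already generated by some $a_0,\dots,a_l$. We use Cartan's division theorem with bounds \cite[\S6.3]{Hor}. It provides a polydisc around $\lambda_0$ on which every bounded holomorphic $a$ with germ in the ideal can be written as $\sum_{i\le l}b_ia_i$, with $\sup|b_i|\le C\sup|a|$. With Cauchy's estimates, this gives
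\[
|a_j(\lambda)|\le C\,2^{-j}\max_{i\le l}|a_i(\lambda)|
\]
on that polydisc. The functions $f(\cdot,\lambda)/\max_{i\le l}|a_i(\lambda)|$ therefore lie in a compact family of holomorphic functions on $|u|<2$ that does not contain $0$. Both quantities in the statement are bounded on such a family. Finitely many polydiscs cover $\Lambda$.
\end{proof}

\end{document}
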